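\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Ind}{\mathbb{I}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\J}{\mathcal{J}}

\begin{document}

\begin{center}
{\LARGE\bf A superpolynomial sum-of-squares lower bound\\[4pt]
for sparse linear regression}

\vspace{.6cm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every design matrix with $d$ columns, exhaustive search predicts a $k$-sparse linear
signal from $O(k\log d)$ observations. We prove, without any complexity assumption, that the
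sum-of-squares (Lasserre) hierarchy does not achieve this from any number of observations
polynomial in $k\log d$, even at level $k^{1-\epsilon}$. We construct a single design, with
up to $\exp(c(\log d)^c(\log k)^{1-c})$ rows, on which the hierarchy regards \emph{every}
response vector in a fine grid as an exact sum of $k$ columns. The result concerns the full
hierarchy in the coefficients and their support indicators, and holds even for binary
coefficients. It follows that the relaxed estimator, whose output may be dense, has trivial
prediction error, and that the hierarchy cannot certify the accuracy of any other estimate.
For polylogarithmic sparsity, the failure persists up to a sample size that is exponential
in a power of $k$. The relaxed estimator also fails for correlated Gaussian designs.
\end{abstract}

\section{Introduction}

Sparse linear regression has a complete minimax theory, but it is still not known how much
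of that theory can be realized by efficient algorithms. In the standard model, one is given
a design matrix $X\in\R^{n\times d}$ and a response
\begin{equation}\label{eq:model}
y=X\theta^*+w,\qquad w\sim N(0,\sigma^2I_n),
\end{equation}
where $\theta^*$ has at most $k$ non-zero entries. An estimate $\widehat\theta$ is judged by
its prediction error $\frac1n\|X(\widehat\theta-\theta^*)\|_2^2$. A search over all supports
achieves error of order $\sigma^2k\log(d)/n$ for every design~\cite{BTW07,RWY11}, at a cost
of roughly $d^k$ operations. Comparable guarantees for the Lasso need a restricted eigenvalue
condition on $X$~\cite{BRT09}.

Zhang, Wainwright and Jordan~\cite{ZWJ14} showed that some such condition is needed by every
polynomial-time estimator, unless $\mathbf{NP}\subset\mathbf{P/poly}$, provided that the
estimator must return a $k$-sparse vector. Other hardness results for sparse outputs appear
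in~\cite{FKT15,GVV24}. For prediction, however, there is no reason to insist on a sparse
output, and a convex relaxation typically does not produce one. There are also known obstacles
to removing a restriction of this kind by an NP-hardness argument~\cite{ABX08}.

Much less has been established for dense outputs. There are lower bounds for
coordinate-separable $M$-estimators~\cite{ZWJ17} and for the preconditioned
Lasso~\cite{KKMR21}. Evidence against broader classes of algorithms comes from Buhai, Ding and
Tiegel~\cite{BDT24} and from Kelner et al.~\cite{KKMR24}, who reduce from sparse PCA with a
negative spike and obtain a threshold near $n=k^2$. That threshold is the limit of the
instances in~\cite{BDT24}, since the Lasso solves them from $O(k^2\log d)$ observations. These
results leave open the possibility that a sufficiently strong convex relaxation succeeds on
every design once $n$ exceeds a fixed polynomial in $k\log d$.

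The natural candidate is the sum-of-squares, or Lasserre, hierarchy~\cite{Las01,Par00}, whose
level $D$ is a semidefinite program of size $d^{O(D)}$. Zhang et al.~\cite{ZWJ17} conjectured
that no fixed level, applied to a Boolean reformulation of the problem~\cite{PWE15}, attains
the optimal rate. More recently, Chandrasekaran, Meka and Stavropoulos~\cite{CMS25} gave an
efficient algorithm for random supports, and pointed to the absence of sum-of-squares lower
bounds for the general problem.

We prove such a lower bound for the hierarchy that lifts the coefficients and the support
indicators jointly. For each $\epsilon>0$ there is a constant $c>0$ for which level
$k^{1-\epsilon}$ fails at sample sizes up to
\[
n=\exp\big(c\,(\log d)^{c}(\log k)^{1-c}\big),
\]
whenever $k\ge(\log d)^{1/c}$. The failure is total: on our design, the relaxation fits every
response vector in a fine grid with no residual at all. Thus a computation whose exponent is
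nearly that of exhaustive search learns essentially nothing about $X\theta^*$ from the
sparsity of $\theta^*$, although the sample size may exceed any given power of $k\log d$.

Section~\ref{sec:background} defines the estimators and the relaxation.
Section~\ref{sec:main} states the main theorem and its statistical consequences, and
Section~\ref{sec:proof} proves it. Two probabilistic lemmas and the proofs of the corollaries
are given in the appendices.

\section{Background and problem set-up}\label{sec:background}

We first recall the statistical benchmark, and then describe its convex relaxations. All
logarithms are natural, and $[N]$ denotes $\{1,\dots,N\}$.

\subsection{The $\ell_0$-based estimator}

Given a sparsity budget $s$, let $\widehat\theta_{\ell_0}$ minimize $\|y-X\theta\|_2^2$ over
vectors with $\|\theta\|_0\le s$. The following guarantee is standard~\cite{BTW07,RWY11}; we
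quote it in the form of~\cite[Proposition~1]{ZWJ14}, and use it only for comparison.

\begin{proposition}[Prediction error of exhaustive search]\label{prop:l0}
For universal constants $c_1,c_2>0$, every design $X$ and every $\theta^*$ with
$\|\theta^*\|_0\le s$, the bound
\[
\frac1n\|X(\widehat\theta_{\ell_0}-\theta^*)\|_2^2\le c_1\frac{\sigma^2s\log d}{n}
\]
holds with probability at least $1-2e^{-c_2s\log d}$.
\end{proposition}

\subsection{Sum-of-squares relaxations}

A vector $\theta\in\R^d$ is $s$-sparse exactly when there is a vector $z\in\R^d$ satisfying
\begin{equation}\label{eq:axioms}
z_j^2=z_j\quad\text{and}\quad\theta_jz_j=\theta_j\quad\text{for all }j\in[d],
\qquad\sum_{j=1}^dz_j\le s.
\end{equation}
The hierarchy replaces a distribution over solutions of this system by a functional that
resembles one on polynomials of low degree.

\begin{definition}[Sparse pseudo-expectations]
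A \emph{pseudo-expectation of level $D$} is a linear functional $\pE$ on the real polynomials
in $(\theta,z)$ of degree at most $2D$, such that $\pE[1]=1$ and $\pE[p^2]\ge0$ whenever
$\deg p\le D$. It \emph{satisfies} an equation $f=0$ if $\pE[pf]=0$ whenever
$\deg(pf)\le2D$. It satisfies an inequality $f\ge0$ if $\pE[p^2f]\ge0$ whenever
$\deg(p^2f)\le2D$. We call $\pE$ \emph{$s$-sparse} if it satisfies~\eqref{eq:axioms}.
\end{definition}

A \emph{level-$D$ proof} of an inequality $h\ge0$ from a system of constraints writes $h$ as a
sum of squares, polynomial multiples of the equations, and sum-of-squares multiples of the
inequalities, with every term of degree at most $2D$. If such a proof exists, then
$\pE[h]\ge0$ for each level-$D$ pseudo-expectation that satisfies the system.

\begin{definition}[The relaxed estimator]
Choose an $s$-sparse pseudo-expectation of level $D$ that minimizes $\pE\|y-X\theta\|_2^2$ to
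within an additive tolerance $\sigma^2$, and set $\widehat\theta_D:=\pE[\theta]$.
\end{definition}

The tolerance avoids the question of whether the infimum is attained, and our results hold for
every admissible choice. The vector $\widehat\theta_D$ need not be sparse. The relaxed
problem is unchanged, up to a change of variables, if the columns of $X$ are rescaled. Hence no
normalization of the design is needed.

\section{Main result and its consequences}\label{sec:main}

The signals $X\theta$ with $k$-sparse $\theta$ lie in $\binom dk$ subspaces of dimension at
most $k$. When $n\gg k\log d$, a typical vector is almost orthogonal to all of them, which is
the reason for Proposition~\ref{prop:l0}. Our main result gives a design for which this fact
is invisible to the hierarchy.

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1)$ there is a constant $c=c(\epsilon)>0$ with the following
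property. Let $k,n,d\ge2$ be integers such that
\begin{equation}\label{eq:range}
k\ge(\log d)^{1/c}\qquad\text{and}\qquad
k<n\le\exp\big(c\,(\log d)^c(\log k)^{1-c}\big).
\end{equation}
Then there is a rational matrix $X\in\R^{n\times d}$ such that, for every $\mu\in\Z^n$ with
$\|\mu\|_\infty\le n^3$, some pseudo-expectation of level $\lfloor k^{1-\epsilon}\rfloor$
satisfies
\begin{equation}\label{eq:system}
X\theta=\mu,\qquad\theta=z,\qquad z_j^2=z_j\ \text{ for all }j,\qquad\sum_{j=1}^dz_j=k.
\end{equation}
In particular, this pseudo-expectation is $k$-sparse.
\end{theorem}

Two choices of parameters illustrate the range~\eqref{eq:range}. First, for any constant
$A>1$ and all large $k$, we may take $n=\lfloor k^A\rfloor$ and $d=\lceil k^B\rceil$ with
$B=(A/c)^{1/c}$. The gap therefore exceeds any given polynomial even when all dimensions are
polynomially related. Second, with $k=\lceil(\log d)^{1/c}\rceil$ we may take
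$n=\exp(\Omega(k^{c^2}))$, while $k\log d\le k^{1+c}$.

We now turn to the statistical consequences, which are proved in Appendix~\ref{app:cor}.

\begin{corollary}[Fixed design]\label{cor:fixed}
Under the conditions~\eqref{eq:range}, for each $\sigma>0$ there is a design
$X\in\R^{n\times d}$ with the following property. Let $1\le D\le k^{1-\epsilon}$ and $s\ge k$,
and let $\theta^*$ be any vector with $\|\theta^*\|_0\le s-k$. With probability at least
$1-2e^{-n/200}$ in the model~\eqref{eq:model}:
\begin{enumerate}
\item[(a)] The relaxed estimator with budget $s$ satisfies
\[
\frac1n\|X(\widehat\theta_D-\theta^*)\|_2^2\ge\frac34\sigma^2.
\]
\item[(b)] For every $\widehat\theta\in\R^d$, there is an $s$-sparse pseudo-expectation of
level $D$ that satisfies the constraint $\|y-X\theta\|_2^2\le\|w\|_2^2$ and has
\[
\frac1n\,\pE\|X(\theta-\widehat\theta)\|_2^2\ge\frac12\sigma^2.
\]
\end{enumerate}
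\end{corollary}

With $s=2k$, part~(a) says that the relaxation fails at \emph{every} $k$-sparse regression
vector. Its error is comparable to that of predicting $y$ itself, whereas exhaustive search
with the same budget has error $O(\sigma^2k\log(d)/n)$. Part~(b) is not tied to a particular
estimator. A common way to design an algorithm is to give a low-degree proof that every sparse
vector fitting the data is close to some estimate. Here there is no such proof for any
estimate, including $\theta^*$ itself.

The design need not be deterministic.

\begin{corollary}[Gaussian design]\label{cor:gauss}
Suppose that the conditions~\eqref{eq:range} hold with $4n$ in place of $n$. For each
$\sigma>0$ there is a positive semidefinite matrix $\Sigma\in\R^{d\times d}$ with the following
property. Let the $n$ rows of the design be independent $N(0,\Sigma)$ vectors, independent of
the noise, and let $D,s,\theta^*$ be as in Corollary~\ref{cor:fixed}. With probability at least
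$1-4e^{-n/200}$, the prediction error of $\widehat\theta_D$ on the sample is at least
$\frac34\sigma^2$, and
\[
(\widehat\theta_D-\theta^*)^\top\Sigma\,(\widehat\theta_D-\theta^*)\ge\frac{\sigma^2}{20}.
\]
\end{corollary}

Theorem~\ref{thm:main} also limits preconditioning and feature
adaptation~\cite{KKMR21,KKMR23}. These methods seek a small convex set $\mathcal K$, such as an
$\ell_1$-ball over a new dictionary, that contains all sparse signals of norm at most $R$.
Take $\sqrt n<R\le n^3$, and suppose that $\mathcal K$ is an intersection of half-spaces
$\{u:\langle v,u\rangle\le h\}$, where each inequality $\langle v,X\theta\rangle\le h$ has a
level-$\lfloor k^{1-\epsilon}\rfloor$ proof from $k$-sparsity and $\|X\theta\|_2^2\le R^2$. By
the theorem, $\mathcal K$ contains every integer point of norm at most $R$. By convexity, it
contains the whole ball of radius $R-\sqrt n$. This holds however much computation went into
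finding $\mathcal K$.

We stress what is not proved. Theorem~\ref{thm:main} concerns the sum-of-squares hierarchy, and
does not establish hardness for all polynomial-time algorithms. Like the classical lower bounds
for parity constraints~\cite{Gri01,Sch08}, it exploits the weakness of the hierarchy on linear
equations over a finite field. The design is extremely ill-conditioned, and we have not tried
to optimize the small constant $c$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A vector $\mu$ with $n$ entries is trivially a sum of $n$ columns, one for each coordinate. We
lower the number of columns repeatedly, each time from $N^{1+\alpha}$ to $N$. Counting shows
that this cannot go on for long with true solutions, but we show that it can with
pseudo-expectations. Section~\ref{sec:iterate} states the compression step and deduces the
theorem. Section~\ref{sec:matrix} builds the matrix for one step, and
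Section~\ref{sec:functional} builds the pseudo-expectation.

The construction combines several known ideas. Recovering a symbol by interpolation along a
line is the basic device of locally decodable codes~\cite{BF90,KT00}, and storing the symbol in
the direction of the line is familiar from matching-vector codes~\cite{Yek08,Efr09}. Short
codes are joined along a sparse graph in the manner of Tanner~\cite{Tan81}. The positivity
argument follows Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08}; see
Tulsiani~\cite{Tul09} for larger fields and for reductions within the hierarchy. A map whose
range appears to a proof system to contain every point is a generator in the sense of
Alekhnovich et al.~\cite{ABRW04}.

\subsection{A compression step and its iteration}\label{sec:iterate}

Let $\Omega$ be a finite alphabet. For $x\in\Omega^K$, let
$\ind(x)\in\{0,1\}^{[K]\times\Omega}$ be the vector with entries
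$\ind(x)_{a,v}=\Ind[x_a=v]$. It has exactly $K$ ones. Write $\J_r$ for the complex span of the
functions on $\Omega^K$ that depend on at most $r$ coordinates. A polynomial of degree $r$ in
$\ind(x)$ belongs to $\J_r$.

A \emph{local functional of level $D$} on $\Omega^K$ is a linear map
$\Lambda:\J_{2D}\to\mathbb C$ such that $\Lambda[1]=1$ and $\Lambda[|h|^2]\ge0$ for all
$h\in\J_D$. It is real on real functions, because the real functions in $\J_{2D}$ are spanned
by products of two real functions in $\J_D$, and hence by squares.

\begin{lemma}[Compression]\label{lem:compress}
For each $\alpha\in(0,\frac1{42}]$ there is an $N_0$ such that the following holds. Let
$N\ge N_0$ and $K=\lceil N^{1+\alpha}\rceil$, and let $\Omega$ satisfy
$\log N\le\log|\Omega|\le N^{\alpha/3}$. Then there are an alphabet $\Omega'$ with
\[
\log N\le\log|\Omega'|\le\frac{80}{\alpha}\log|\Omega|
\]
and a rational matrix $B$ of size $K|\Omega|\times N|\Omega'|$ with the following property.
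For every local functional $\Lambda$ of level $\lfloor K^{1-21\alpha}\rfloor$ on $\Omega^K$,
there is a local functional $\Lambda'$ of level $\lfloor N^{1-21\alpha}\rfloor$ on
$(\Omega')^N$ such that
\begin{equation}\label{eq:moments}
\Lambda'\big[Q(B\ind(\lambda))\big]=\Lambda\big[Q(\ind(x))\big]
\qquad\text{for every polynomial $Q$ of degree at most two.}
\end{equation}
\end{lemma}

The matrix $B$ does not depend on $\Lambda$. This is why one design serves for all responses.

\paragraph{Choice of parameters.}
Set $\alpha=\epsilon/42$, and define $K_0=k$ and $K_{i+1}=\lceil K_i^{1+\alpha}\rceil$. Let
$L\ge1$ be the first index with $K_L\ge n$. Put
\[
\rho=\frac{\log n}{\log k}>1\qquad\text{and}\qquad
\beta=\frac{\log(80/\alpha)}{\log(1+\alpha)}.
\]
Since $K_{L-1}<n$, we have $(1+\alpha)^{L-1}<\rho$, and so
$(80/\alpha)^L\le(80/\alpha)\rho^\beta$. Take $c\le\min\{\alpha/400,\,1/(\beta+1)\}$. The
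conditions~\eqref{eq:range} give $1<\rho\le c(\log d/\log k)^c$, whence
\begin{equation}\label{eq:size}
\log k+4\Big(\frac{80}{\alpha}\Big)^L\log n
\;\le\;\frac{400}{\alpha}\rho^{\beta+1}\log k\;\le\;\log d\;\le\;k^{\alpha/3}.
\end{equation}
In particular $\log d\ge2$, so that $k\ge2^{1/c}$. By decreasing $c$, we may therefore assume
that $k\ge\max\{N_0,10^4\}$ and $k^{\epsilon/2}\ge2$.

\paragraph{The design matrix.}
Let $\Omega_L=\{-n^3,\dots,n^3\}$, which satisfies $\log K_{L-1}\le\log|\Omega_L|\le4\log n$.
For $i=L-1,\dots,0$, apply Lemma~\ref{lem:compress} with $N=K_i$ and $\Omega=\Omega_{i+1}$,
and call the resulting alphabet and matrix $\Omega_i$ and $B_i$. The hypotheses hold at each
step. The lower bound on the alphabet size is supplied by the previous step, and the upper
bound follows from $\log|\Omega_i|\le4(80/\alpha)^{L-i}\log n$ and~\eqref{eq:size}. The same
estimate shows that $k|\Omega_0|\le d$.

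Let $V$ be the integer matrix with $V\ind(x)=(x_1,\dots,x_n)$ for all $x\in\Omega_L^{K_L}$,
whose row $a$ has entry $v$ in column $(a,v)$ and zeros elsewhere. Define
\[
X=V\,B_{L-1}\cdots B_1B_0,
\]
and append zero columns until there are $d$ of them.

\paragraph{The pseudo-expectation.}
Given $\mu$, let $\Lambda_L$ be evaluation at the point $(\mu,0,\dots,0)\in\Omega_L^{K_L}$.
This is a local functional of every level. Lemma~\ref{lem:compress} successively gives
functionals $\Lambda_{L-1},\dots,\Lambda_0$. The last one is defined on $\Omega_0^k$ and has
level $\lfloor k^{1-\epsilon/2}\rfloor\ge2D$, where $D=\lfloor k^{1-\epsilon}\rfloor$. Let
$\theta(\lambda)\in\{0,1\}^d$ be $\ind(\lambda)$ padded with zeros. Applying~\eqref{eq:moments}
a total of $L$ times yields
\begin{equation}\label{eq:zero}
\Lambda_0\big[\|X\theta(\lambda)-\mu\|_2^2\big]=\Lambda_L\big[\|V\ind(x)-\mu\|_2^2\big]=0.
\end{equation}
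Now set $\pE[p]=\Lambda_0[p(\theta(\lambda),\theta(\lambda))]$, which is a pseudo-expectation of
level $D$. The last three constraints in~\eqref{eq:system}, as well as
$\theta_jz_j=\theta_j$, hold for every $\lambda$, so $\pE$ satisfies them. If $\deg p\le2D$,
then the Cauchy--Schwarz inequality for $\Lambda_0$ and equation~\eqref{eq:zero} give
$\pE[p\cdot(X\theta-\mu)_i]=0$ for every $i$. This proves Theorem~\ref{thm:main}, given
Lemma~\ref{lem:compress}.

\subsection{Construction of the matrix}\label{sec:matrix}

We now prove Lemma~\ref{lem:compress}. Define
\[
\Delta=\lceil N^\alpha\rceil,\quad m=\Big\lceil\frac{\log|\Omega|}{\log\Delta}\Big\rceil,
\quad g=(\Delta-1)m,\quad G=g+1,\quad W=N^{1-20\alpha},\quad D=\lfloor N^{1-21\alpha}\rfloor,
\]
and identify $\Omega$ with a subset of $\{0,\dots,\Delta-1\}^m$. Fix a prime
$q\in[K^4,2K^4]$. For $u\in\F_q$, let $\res(u)\in\{0,\dots,q-1\}$ be its integer
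representative. When $N_0$ is large enough, we have
\begin{gather}
m\le\frac{2\log|\Omega|}{\alpha\log N}\le N^{\alpha/3},\qquad G\le N^{2\alpha},\qquad
G\Delta\le N,\qquad 2^{14}\le q\le N^5,\label{eq:par1}\\
64D\le W,\qquad 36G+32\le W,\qquad 22mD\le K^{1-21\alpha}.\label{eq:par2}
\end{gather}
The last inequality uses $K^{1-21\alpha}\ge N^{1-21\alpha}N^{\alpha/2}$.

The first ingredient is a real-linear rule that reads the direction of a line from $G$ of its
points, wherever the line is located. For $v\in\Omega$, $b\in\{0,\dots,g\}$ and $P\in\Z^m$, set
\[
\phi_{v,b}(P)=\frac{(-1)^{g-b}}{b!\,(g-b)!}\ \prod_{i=1}^m\
\prod_{\substack{0\le u<\Delta\\u\ne v_i}}\frac{P_i-ub}{v_i-u}.
\]

\begin{lemma}\label{lem:line}
For all $r\in\Z^m$ and $v,v'\in\Omega$, we have $\sum_{b=0}^g\phi_{v,b}(r+bv')=\Ind[v'=v]$.
\end{lemma}

\begin{proof}
At $P=r+bv'$, the double product is a polynomial $\pi(b)$ of degree at most $g$. Its
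coefficient of $b^g$ is $\prod_i\prod_{u\ne v_i}(v_i'-u)/(v_i-u)=\Ind[v'=v]$. By Lagrange
interpolation at $0,\dots,g$, this coefficient equals $\sum_b(-1)^{g-b}\pi(b)/(b!\,(g-b)!)$.
\end{proof}

We refer to the $K$ old coordinates as \emph{items} and to the $N$ new coordinates as
\emph{holders}. Item $a$ has $G$ \emph{shares} $(a,0),\dots,(a,g)$, which stand for the points
of a line with direction $x_a$. The next lemma distributes the shares among the holders.

\begin{lemma}\label{lem:graph}
There is a map $\tau$ from shares to holders such that:
\begin{enumerate}
\item[(a)] the shares of any one item go to distinct holders;
\item[(b)] if $F$ is a set of shares with $1\le|F|\le W$, and no item has exactly one share in
$F$, then $|\tau(F)|>|F|/4$.
\end{enumerate}
\end{lemma}

A holder will describe all of its points by a few polynomials over $\F_q$. Since
Lemma~\ref{lem:line} needs integer points, the holder must also record where a wrap-around
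modulo $q$ has occurred. The following lemma ensures that there are very few places where this
can happen. We regard $[K]$ as a subset of $\F_q$.

\begin{lemma}\label{lem:shift}
There are $\xi_1,\dots,\xi_K\in\F_q$ such that, for every polynomial $f$ over $\F_q$ of degree
at most six, at most $14$ items $a$ satisfy $\res(f(a)+\xi_a)<K$.
\end{lemma}

\noindent Both lemmas are proved in Appendix~\ref{app:tech}. We call the items in
Lemma~\ref{lem:shift} \emph{low} for $f$, and list them in increasing order.

\paragraph{The new alphabet.}
A label $(f,\kappa)\in\Omega'$ consists of a tuple $f=(f_1,\dots,f_m)$ of polynomials over
$\F_q$ of degree at most six, and an array $\kappa\in\{0,1\}^{m\times14}$ of carry bits. Thus
$|\Omega'|=(2^{14}q^7)^m$, and~\eqref{eq:par1} gives
\[
\log N\le\log|\Omega'|\le8m\log q\le40m\log N\le\frac{80}{\alpha}\log|\Omega|.
\]
For each item $a$, the label determines a point $P_a(f,\kappa)\in\Z^m$ with coordinates
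\[
P_a(f,\kappa)_i=\res(f_i(a)+\xi_a)+
\begin{cases}q\,\kappa_{i,j}&\text{if $a$ is the $j$th low item for $f_i$,}\\
0&\text{if $a$ is not low for $f_i$.}\end{cases}
\]
The entry of $B$ in row $(a,v)$ and column $(t,(f,\kappa))$ is $\phi_{v,b}(P_a(f,\kappa))$ if
$t=\tau(a,b)$, and is zero if $t$ holds no share of $a$. By Lemma~\ref{lem:graph}(a), this is
well defined. For $\lambda\in(\Omega')^N$, we then have
\begin{equation}\label{eq:B}
(B\ind(\lambda))_{a,v}=\sum_{b=0}^g\phi_{v,b}\big(P_a(\lambda_{\tau(a,b)})\big).
\end{equation}

\paragraph{Intended labels.}
Let $x\in\Omega^K$, and let $\mathbf f=(f^1,\dots,f^N)$ assign a tuple of polynomials to each
holder. We define $\lambda_t(x,\mathbf f)=(f^t,\kappa^t)$ as follows. If $f^t_i$ has a $j$th
low item $a$, and $t=\tau(a,b)$ for some $b$, then
\[
\kappa^t_{i,j}=\Ind\big[\res(f^t_i(a)+\xi_a)<b\,x_{a,i}\big].
\]
Otherwise $\kappa^t_{i,j}=0$. The key feature of this definition is that
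\begin{equation}\label{eq:local}
\text{$\lambda_t(x,\mathbf f)$ is determined by $f^t$ and at most $14m$ coordinates of $x$,
selected by $f^t$.}
\end{equation}
By the \emph{equations of item $a$} we mean the linear equations
\begin{equation}\label{eq:item}
f^{\tau(a,b)}(a)=f^{\tau(a,0)}(a)+b\,x_a\quad\text{in }\F_q^m,\qquad b=1,\dots,g.
\end{equation}

\begin{lemma}\label{lem:decode}
If the equations of item $a$ hold, then $(B\ind(\lambda(x,\mathbf f)))_{a,v}=\ind(x)_{a,v}$ for
all $v\in\Omega$.
\end{lemma}

\begin{proof}
Let $r_i=\res(f_i^{\tau(a,0)}(a)+\xi_a)$. By~\eqref{eq:B} and Lemma~\ref{lem:line}, it is
enough to show that $P_a(\lambda_{\tau(a,b)})=r+bx_a$ for each $b$. Fix $b$ and $i$, and put
$p=\res(f_i^{\tau(a,b)}(a)+\xi_a)$. We have $p\equiv r_i+bx_{a,i}\pmod q$, and
$0\le bx_{a,i}<K<q$ by~\eqref{eq:par1}. If $r_i+bx_{a,i}<q$, then
$p=r_i+bx_{a,i}\ge bx_{a,i}$, and no carry is added. Otherwise
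$p=r_i+bx_{a,i}-q<bx_{a,i}<K$. In this case $a$ is low and its carry bit is one, so $q$ is
added.
\end{proof}

\subsection{Construction of the functional}\label{sec:functional}

There are far too few holders for the equations~\eqref{eq:item} to be solvable for all $x$. We
show that they are always consistent at low degree, in a way that depends locally on $x$.

Let $\omega(u)=\exp(2\pi\sqrt{-1}\,u/q)$. The characters of the space of assignments
$\mathbf f$ are $\chi_\gamma(\mathbf f)=\omega(\sum_t\gamma_t(f^t))$, where each $\gamma_t$ is
an $\F_q$-linear form. Write $|\gamma|$ for the number of holders with $\gamma_t\ne0$.

A \emph{combination} is an array $\eta=(\eta_{a,b})$ of vectors in $\F_q^m$, indexed by the
shares, such that $\sum_b\eta_{a,b}=0$ for every item $a$. Its weight $|\eta|$ is the number of
shares with $\eta_{a,b}\ne0$. Define
\[
(\partial\eta)_t(f^t)=\sum_{(a,b):\,\tau(a,b)=t}\langle\eta_{a,b},f^t(a)\rangle
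\qquad\text{and}\qquad
\psi_\eta(x)=\omega\Big(\sum_{a,b}b\,\langle\eta_{a,b},x_a\rangle\Big).
\]
The map $\partial$ is linear, and $\psi_{\eta+\eta'}=\psi_\eta\psi_{\eta'}$. No item has exactly
one share in the support of $\eta$, so $\psi_\eta$ depends on at most $|\eta|/2$ coordinates
of~$x$.

\begin{lemma}\label{lem:expand}
Every combination with $|\eta|\le W$ satisfies $|\eta|\le8|\partial\eta|$.
\end{lemma}

\begin{proof}
Assume $\eta\ne0$. By Lemma~\ref{lem:graph}(b), its support meets more than $|\eta|/4$ holders.
At most $|\eta|/8$ of these hold eight or more shares from the support. Each remaining holder
$t$ has between one and seven such shares, and they belong to distinct items. A polynomial of
degree at most six can take arbitrary values at seven distinct points, so
$(\partial\eta)_t\ne0$.
\end{proof}

Call $\eta$ \emph{short} if $|\eta|\le W/2$. By Lemma~\ref{lem:expand}, two short combinations
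with the same image under $\partial$ are equal. For each $x\in\Omega^K$, we may therefore
define a linear functional $M_x$ on all functions of $\mathbf f$ by
\[
M_x[\chi_\gamma]=\begin{cases}\psi_\eta(x)&\text{if $\gamma=\partial\eta$ for a short $\eta$,}\\
0&\text{otherwise.}\end{cases}
\]
For a function $H$ on $(\Omega')^N$, define a function $TH$ on $\Omega^K$ by
$(TH)(x)=M_x[H(\lambda(x,\cdot))]$. The map $T$ is linear, and $T1=1$.

\begin{lemma}\label{lem:transfer}
The map $T$ has the following properties.
\begin{enumerate}
\item[(a)] If $H\in\J_{2D}$, then $TH\in\J_{44mD}$.
\item[(b)] If $H\in\J_D$, then $T(|H|^2)$ is a finite sum of terms $|h|^2$ with $h\in\J_{22mD}$.
\item[(c)] If $H(\lambda)=Q(B\ind(\lambda))$ with $\deg Q\le2$, then $(TH)(x)=Q(\ind(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $H\in\J_r$ has an expansion
\begin{equation}\label{eq:fourier}
H(\lambda(x,\mathbf f))=\sum_{|\gamma|\le r}h_\gamma(x)\chi_\gamma(\mathbf f),
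\qquad h_\gamma\in\J_{14mr}.
\end{equation}
To see this, we may suppose that $H$ depends on only $r$ holders. Then only characters
supported on these holders occur. Each coefficient $h_\gamma$ is an average over $\mathbf f$ of
functions of $x$, and by~\eqref{eq:local} each of these functions depends on at most $14mr$
coordinates.

\emph{Part (a).} Use~\eqref{eq:fourier} with $r=2D$. A term that survives in $TH$ has the form
$h_\gamma\psi_\eta$, where $|\eta|\le16D$ by Lemma~\ref{lem:expand}. It therefore lies in
$\J_{28mD+8D}\subseteq\J_{44mD}$.

\emph{Part (b).} For $|\gamma|,|\gamma'|\le D$, write $\gamma\sim\gamma'$ if
$\gamma-\gamma'=\partial\eta$ for a short $\eta$. Such an $\eta$ has weight at most $16D$.
Since $32D\le W/2$, the sum or difference of two such combinations is short. Hence $\sim$ is
an equivalence relation.

In each class $\mathcal C$, fix a representative $\gamma_{\mathcal C}$. For
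$\gamma\in\mathcal C$, let $\eta_\gamma$ be the short combination with
$\partial\eta_\gamma=\gamma-\gamma_{\mathcal C}$. If $\gamma\sim\gamma'$, then
$\eta_\gamma-\eta_{\gamma'}$ is short, and so
$M_x[\chi_{\gamma-\gamma'}]=\psi_{\eta_\gamma}(x)\overline{\psi_{\eta_{\gamma'}}(x)}$. For
inequivalent pairs, $M_x[\chi_{\gamma-\gamma'}]=0$. Using~\eqref{eq:fourier} with $r=D$, we
obtain
\[
T(|H|^2)=\sum_{\mathcal C}\Big|\sum_{\gamma\in\mathcal C}h_\gamma\,\psi_{\eta_\gamma}\Big|^2.
\]
Each inner sum lies in $\J_{14mD+8D}\subseteq\J_{22mD}$.

\emph{Part (c).} By linearity, we may take $Q$ to be a monomial. It involves a set $A$ of at
most two items. Fix $x$, and let
\[
R(\mathbf f)=Q\big(B\ind(\lambda(x,\mathbf f))\big)-Q(\ind(x)).
\]
We must show that $M_x[R]=0$. Let $\mathcal E$ be the group of combinations supported on the
shares of items in $A$. Its members have weight at most $2G$. By orthogonality of characters,
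\[
I(\mathbf f)=\frac1{|\mathcal E|}\sum_{\eta\in\mathcal E}
\chi_{\partial\eta}(\mathbf f)\,\overline{\psi_\eta(x)}
\]
is the indicator that $f^{\tau(a,b)}(a)-bx_a$ is independent of $b$ for each $a\in A$. In other
words, it indicates that the equations of these items hold. Lemma~\ref{lem:decode} thus shows
that $RI$ vanishes identically.

We claim that
\begin{equation}\label{eq:shift}
M_x[\chi_{\gamma+\partial\eta}]=\psi_\eta(x)\,M_x[\chi_\gamma]
\qquad\text{whenever $|\gamma|\le2$ and $\eta\in\mathcal E$.}
\end{equation}
Both $\gamma$ and $\gamma+\partial\eta$ involve at most $2G+2$ holders. If either is the image
of a short combination, then that combination has weight at most $16G+16$ by
Lemma~\ref{lem:expand}. Adding or subtracting $\eta$ gives a combination for the other one, of
weight at most $18G+16\le W/2$, and~\eqref{eq:shift} follows. If neither is such an image, then
both sides vanish. Since $R$ involves only characters with $|\gamma|\le2$,
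equation~\eqref{eq:shift} gives $M_x[R]=M_x[RI]=0$.
\end{proof}

To finish the proof of Lemma~\ref{lem:compress}, set $\Lambda'[H]=\Lambda[TH]$.
By~\eqref{eq:par2}, the level of $\Lambda$ is at least $22mD$. Part~(a) of
Lemma~\ref{lem:transfer} then shows that $\Lambda'$ is defined on $\J_{2D}$. Part~(b) shows
that it is a local functional of level $D$, and part~(c) gives~\eqref{eq:moments}.

\section{Conclusion}

On ill-conditioned designs, the sum-of-squares hierarchy needs superpolynomially more
observations than exhaustive search, even at a level close to the sparsity. The lower bound
is unconditional and places no sparsity requirement on the output. It applies to the relaxed
least-squares estimator and to every accuracy guarantee that the hierarchy can certify. We have
not determined the exact sample complexity of the hierarchy. Nor have we obtained a comparable
bound for all polynomial-time estimators from a worst-case assumption such as the one
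in~\cite{ZWJ14}.

\appendix

\section{Technical lemmas for Theorem~\ref{thm:main}}\label{app:tech}

\subsection{Proof of Lemma~\ref{lem:graph}}

Choose $G$ disjoint classes of holders, indexed by $b=0,\dots,g$, each of size
$\lfloor N/G\rfloor\ge N/(2G)$. Draw the values $\tau(a,b)$ independently, with $\tau(a,b)$
uniform on class $b$. Property~(a) is immediate.

Suppose that~(b) fails for a set $F$ of size $\ell\le W$, which forces $\ell\ge4$. The shares
in $F$ belong to some set of $u=\lfloor\ell/2\rfloor$ items, and they are sent into some set of
$v=\lfloor\ell/4\rfloor$ holders. A given share lands in a given set of $v$ holders with
probability at most $G\ell/(2N)$. The probability of a failure at size $\ell$ is therefore at
most
\begin{align*}
\binom Ku\binom{uG}{\ell}\binom Nv\Big(\frac{G\ell}{2N}\Big)^\ell
&\le\Big[\Big(\frac{2eK}{\ell}\Big)^{1/2}\,\frac{eG}{2}\,\Big(\frac{4eN}{\ell}\Big)^{1/4}\,
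\frac{G\ell}{2N}\Big]^\ell\\
&\le\Big[3G^2\Big(\frac KN\Big)^{1/2}\Big(\frac\ell N\Big)^{1/4}\Big]^\ell .
\end{align*}
Here we used $\binom Ku\le(eK/u)^u$, and the fact that $(eK/u)^u$ increases for $u\le K$. Since
$G\le N^{2\alpha}$, $K/N\le2N^\alpha$ and $\ell/N\le N^{-20\alpha}$, the last bracket is at
most $3\sqrt2\,N^{-\alpha/2}$. This is at most $1/2$ for large $N$. The total probability of
failure is then at most $\sum_{\ell\ge4}2^{-\ell}<1$.

\subsection{Proof of Lemma~\ref{lem:shift}}

Draw $\xi_1,\dots,\xi_K$ independently and uniformly from $\F_q$. For a fixed polynomial, the
items are low independently, each with probability $K/q$. There are $q^7$ polynomials of degree
at most six. Since $K^2\le q^{1/2}$, the probability that one of them has $15$ low items is at
most
\[
q^7K^{15}(K/q)^{15}\le q^{7}q^{-15/2}<1.
\]

\section{Proofs of the corollaries}\label{app:cor}

We use the constant $c$ chosen in Section~\ref{sec:iterate}, for which $k\ge10^4$. Thus
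$n\ge2500$ in both corollaries. By the chi-squared tail bounds of Laurent and
Massart~\cite{LM00}, the event
\begin{equation}\label{eq:noise}
0.9\,\sigma\sqrt n\le\|w\|_2\le1.2\,\sigma\sqrt n
\end{equation}
has probability at least $1-2e^{-n/200}$.

We also need to translate a pseudo-expectation by $\theta^*$. Let $\pE$ satisfy
\eqref{eq:system} at level $D$, and let $S$ be the support of $\theta^*$, so that
$|S|\le s-k$. Put $z_j'=1$ for $j\in S$ and $z_j'=z_j$ otherwise, and define
$\pE'[p(\theta,z)]=\pE[p(\theta^*+\theta,z')]$. The equations in~\eqref{eq:axioms} are
preserved. So is the inequality, because
\[
s-\sum_jz_j'=(s-|S|-k)+\Big(k-\sum_jz_j\Big)+\sum_{j\in S}z_j
\]
and $\pE[p^2z_j]=\pE[(pz_j)^2]\ge0$ for $\deg p\le D-1$. Thus $\pE'$ is $s$-sparse and satisfies
$X\theta=X\theta^*+\mu$.

\subsection{Proof of Corollary~\ref{cor:fixed}}

Multiply the matrix of Theorem~\ref{thm:main} by $\sigma/n$. The available vectors $\mu$ then
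form a grid of spacing $\sigma/n$ in the cube $[-\sigma n^2,\sigma n^2]^n$. Every point of the
cube is within Euclidean distance $\sigma$ of the grid. We work on the event~\eqref{eq:noise}.

For part~(a), choose a grid point with $\|\mu-w\|_2\le\sigma$. The translated
pseudo-expectation has objective value $\|w-\mu\|_2^2\le\sigma^2$. Consequently, the
pseudo-expectation $\pE$ that defines the estimator obeys
\[
\|y-X\widehat\theta_D\|_2^2\le\pE\|y-X\theta\|_2^2\le2\sigma^2,
\]
where the first step is the Cauchy--Schwarz inequality. It follows that
\begin{equation}\label{eq:overfit}
\|X(\widehat\theta_D-\theta^*)\|_2^2\ge\big(0.9\,\sigma\sqrt n-\sqrt2\,\sigma\big)^2
\ge\tfrac34\sigma^2n.
\end{equation}

For part~(b), choose a grid point with $\|\mu-1.9w\|_2\le\sigma$. Since
$\sigma\le0.1\|w\|_2$, we have $\|w-\mu\|_2\le\|w\|_2$ and $\|\mu\|_2\ge1.8\|w\|_2$. Consider
the two translated pseudo-expectations that satisfy $X\theta=X\theta^*$ and
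$X\theta=X\theta^*+\mu$, respectively. Both satisfy $\|y-X\theta\|_2^2\le\|w\|_2^2$. Any vector
$X\widehat\theta$ is at distance at least $0.9\|w\|_2\ge0.81\sigma\sqrt n$ from one of these
two signals, which proves the claim.

\subsection{Proof of Corollary~\ref{cor:gauss}}

Let $X_0\in\R^{4n\times d}$ be the matrix of Theorem~\ref{thm:main} multiplied by
$\sigma/(4n)$, and set $\Sigma=X_0^\top X_0$. We may write the random design as
$X=\Gamma X_0$, where $\Gamma\in\R^{n\times4n}$ has independent standard Gaussian entries. For
each $t>0$, the singular values of $\Gamma$ lie in $[\sqrt n-t,\,3\sqrt n+t]$ with probability
at least $1-2e^{-t^2/2}$~\cite{DS01}. Take $t=\sqrt n/2$, and assume both this event
and~\eqref{eq:noise}.

The minimum-norm solution $u$ of $\Gamma u=w$ has $\|u\|_2\le2.4\sigma$. Rounding it to the grid
of spacing $\sigma/(4n)$ gives an available vector $\mu$ with
$\|\mu-u\|_2\le\sigma/(4\sqrt n)$. Hence $\|\Gamma\mu-w\|_2\le\sigma$. The translated
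pseudo-expectation satisfies $X\theta=X\theta^*+\Gamma\mu$, so its objective value is at most
$\sigma^2$. The bound~\eqref{eq:overfit} follows as before. Finally,
\[
(\widehat\theta_D-\theta^*)^\top\Sigma\,(\widehat\theta_D-\theta^*)
=\|X_0(\widehat\theta_D-\theta^*)\|_2^2
\ge\frac{\|X(\widehat\theta_D-\theta^*)\|_2^2}{(3.5)^2\,n}\ge\frac{\sigma^2}{20}.
\]

\begin{thebibliography}{99}\small

\bibitem{ABRW04} M.~Alekhnovich, E.~Ben-Sasson, A.~Razborov and A.~Wigderson.
Pseudorandom generators in propositional proof complexity. \emph{SIAM J. Comput.}, 2004.

\bibitem{ABX08} B.~Applebaum, B.~Barak and D.~Xiao.
On basing lower-bounds for learning on worst-case assumptions. \emph{FOCS}, 2008.

\bibitem{BF90} D.~Beaver and J.~Feigenbaum.
Hiding instances in multioracle queries. \emph{STACS}, 1990.

\bibitem{BRT09} P.~Bickel, Y.~Ritov and A.~Tsybakov.
Simultaneous analysis of Lasso and Dantzig selector. \emph{Ann. Statist.}, 2009.

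\bibitem{BDT24} R.-D.~Buhai, J.~Ding and S.~Tiegel.
Computational-statistical gaps for improper learning in sparse linear regression.
arXiv:2402.14103, 2024.

\bibitem{BTW07} F.~Bunea, A.~Tsybakov and M.~Wegkamp.
Aggregation for Gaussian regression. \emph{Ann. Statist.}, 2007.

\bibitem{CMS25} G.~Chandrasekaran, R.~Meka and K.~Stavropoulos.
Sparse linear regression is easy on random supports. arXiv:2511.06211, 2025.

\bibitem{DS01} K.~Davidson and S.~Szarek.
Local operator theory, random matrices and Banach spaces.
\emph{Handbook of the Geometry of Banach Spaces}, vol.~1, 2001.

\bibitem{Efr09} K.~Efremenko.
3-query locally decodable codes of subexponential length. \emph{STOC}, 2009.

\bibitem{FKT15} D.~Foster, H.~Karloff and J.~Thaler.
Variable selection is hard. \emph{COLT}, 2015.

\bibitem{Gri01} D.~Grigoriev.
Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity.
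\emph{Theoret. Comput. Sci.}, 2001.

\bibitem{GVV24} A.~Gupte, N.~Vafa and V.~Vaikuntanathan.
Sparse linear regression and lattice problems. arXiv:2402.14645, 2024.

\bibitem{KT00} J.~Katz and L.~Trevisan.
On the efficiency of local decoding procedures for error-correcting codes. \emph{STOC}, 2000.

\bibitem{KKMR21} J.~Kelner, F.~Koehler, R.~Meka and D.~Rohatgi.
On the power of preconditioning in sparse linear regression. arXiv:2106.09207, 2021.

\bibitem{KKMR23} J.~Kelner, F.~Koehler, R.~Meka and D.~Rohatgi.
Feature adaptation for sparse linear regression. arXiv:2305.16892, 2023.

\bibitem{KKMR24} J.~Kelner, F.~Koehler, R.~Meka and D.~Rohatgi.
Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical
gaps. arXiv:2402.15409, 2024.

\bibitem{Las01} J.~B.~Lasserre.
Global optimization with polynomials and the problem of moments. \emph{SIAM J. Optim.}, 2001.

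\bibitem{LM00} B.~Laurent and P.~Massart.
Adaptive estimation of a quadratic functional by model selection. \emph{Ann. Statist.}, 2000.

\bibitem{Par00} P.~Parrilo.
\emph{Structured Semidefinite Programs and Semialgebraic Geometry Methods in Robustness and
Optimization}. PhD thesis, Caltech, 2000.

\bibitem{PWE15} M.~Pilanci, M.~J.~Wainwright and L.~El~Ghaoui.
Sparse learning via Boolean relaxations. \emph{Math. Program.}, 2015.

\bibitem{RWY11} G.~Raskutti, M.~J.~Wainwright and B.~Yu.
Minimax rates of estimation for high-dimensional linear regression over $\ell_q$-balls.
\emph{IEEE Trans. Inform. Theory}, 2011.

\bibitem{Sch08} G.~Schoenebeck.
Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.

\bibitem{Tan81} R.~M.~Tanner.
A recursive approach to low complexity codes. \emph{IEEE Trans. Inform. Theory}, 1981.

\bibitem{Tul09} M.~Tulsiani.
CSP gaps and reductions in the Lasserre hierarchy. \emph{STOC}, 2009.

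\bibitem{Yek08} S.~Yekhanin.
Towards 3-query locally decodable codes of subexponential length. \emph{J. ACM}, 2008.

\bibitem{ZWJ14} Y.~Zhang, M.~J.~Wainwright and M.~I.~Jordan.
Lower bounds on the performance of polynomial-time algorithms for sparse linear regression.
\emph{COLT}, 2014. arXiv:1402.1918.

\bibitem{ZWJ17} Y.~Zhang, M.~J.~Wainwright and M.~I.~Jordan.
Optimal prediction for sparse linear models? Lower bounds for coordinate-separable
$M$-estimators. \emph{Electron. J. Statist.}, 2017. arXiv:1503.03188.

\end{thebibliography}

\end{document}
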